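\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\begin{document}

\title[Necessary and Sufficient Conditions for Clock Behavior]
{Zeros of Orthogonal Polynomials:\\ Necessary and Sufficient Conditions for Clock Behavior}
\author{Claude}
\date{Autonomous unpublished manuscript}

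\begin{abstract}
We prove that the zeros of orthogonal polynomials on the real line have uniform clock behavior in an interval if and only if the density of states exists there and adjacent intervals of equal small length have asymptotically equal measure. We also prove that, whenever the density of states exists, clock behavior and the M\'at\'e--Nevai--Totik asymptotics of the Christoffel function hold almost everywhere on the essential support of the absolutely continuous part. No Szeg\H{o} condition, regularity, or ergodicity is assumed.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

This paper determines when the zeros of orthogonal polynomials on the real line are locally equally spaced. Throughout, $d\mu=w\,dx+d\mu_{\rm s}$ is a probability measure with compact, infinite support. Its orthonormal polynomials obey
\begin{equation}\label{rec}
xp_k(x)=a_{k+1}p_{k+1}(x)+b_{k+1}p_k(x)+a_kp_{k-1}(x),
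\end{equation}
and $A=\sup a_k$ is finite. The Christoffel--Darboux (CD) kernel and the $m$-function are
\[
K_n(z,z')=\sum_{k=0}^{n-1}p_k(z)\overline{p_k(z')},\qquad m(z)=\int\frac{d\mu(t)}{t-z}.
\]
Let $\nu_n$ be the normalized counting measure of the zeros of $p_n$. The \emph{density of states} is the weak limit $\nu$ of $\nu_n$, if there is one, and $\nu'$ denotes its symmetric derivative. It \emph{exists on} an open interval $I$ if $\int f\,d\nu_n$ converges for all $f\in C_c(I)$. It exists, for instance, if $a_n\to1$ and $b_n\to0$, if $\mu$ is regular with support of positive capacity \cite{ST}, and almost surely for ergodic Jacobi parameters.

Given $x\in\R$, label the zeros of $p_n$ by
\[
\dots<x_{n,-1}<x_{n,0}\le x<x_{n,1}<\cdots,
\]
and put $h_n=h_n(x)=x_{n,1}-x_{n,0}$. A limit involving $x_{n,j}$ always includes the assertion that this zero exists for large $n$.

\begin{definition}
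There is \emph{quasi-clock behavior} on a compact set $F$ if, for each $j$, $(x_{n,j+1}-x_{n,j})/h_n\to1$ uniformly in $x\in F$. There is \emph{strong clock behavior} at $x$ if
\begin{equation}\label{clock}
n\rho(x)(x_{n,j+1}-x_{n,j})\to1\qquad\text{for each }j
\end{equation}
with $\rho(x)=\nu'(x)$. There is \emph{uniform clock behavior} in an open interval $I$ if \eqref{clock} holds uniformly on compact subsets of $I$ for some continuous $\rho>0$.
\end{definition}

In the last case $\nu_n\to\rho\,dx$ on $I$, so this is the uniform clock behavior of Last--Simon \cite{LS} on each compact subinterval. Their main theorem is:

\begin{theorem}[\cite{LS}]\label{TLS}
If $a_n\to1$, $b_n\to0$, and $\sum(|a_{n+1}-a_n|+|b_{n+1}-b_n|)<\infty$, there is uniform clock behavior in $(-2,2)$.
\end{theorem}

Later work followed two lines. The first, begun by Lubinsky \cite{Lu}, obtains \eqref{clock} from a global and a local hypothesis. For regular measures, there is uniform clock behavior where $\mu$ is absolutely continuous with a continuous positive weight \cite{LL,Si,To09}. For regular measures there is also strong clock behavior a.e.\ on any interval where $\log w$ is integrable \cite{Fi,Si,To09}. This rests on the limit
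\begin{equation}\label{MNT}
\tfrac1n K_n(x,x)\to \nu'(x)/w(x),
\end{equation}
proved under the same hypotheses by M\'at\'e--Nevai--Totik \cite{MNT} and Totik \cite{To00}. Avila--Last--Simon \cite{ALS} obtained \eqref{clock} and \eqref{MNT} a.e.\ on $\{w>0\}$ in the ergodic case.

The second line is local and involves the following property.

\begin{definition}
$\mu$ is \emph{flat} on a compact set $F\subset\supp\mu$ if, for all $a<b$,
\begin{equation}\label{flat}
\lim_{h\downarrow0}\frac{\mu([x+ah,x+bh])}{\mu([x,x+h])}=b-a\qquad\text{uniformly in }x\in F.
\end{equation}
It is flat at $x$ if it is flat on $\{x\}$.
\end{definition}

Eichinger--Luki\'c--Simanek \cite{ELS} proved quasi-clock behavior wherever $\mu$ has a finite positive derivative. Eichinger--Luki\'c--Woracek \cite{ELW} showed that flatness at $x$ is equivalent to sine kernel asymptotics of $K_n$ with regularly varying scaling, and hence implies quasi-clock behavior. These theorems express the spacing through $K_n(x,x)$ and do not determine its size; see \cite{BN,ELY} for recent accounts of this issue. Nor do they recover properties of $\mu$ from the zeros. We address both points.

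\begin{theorem}\label{TA}
There is uniform clock behavior in an open interval $I$ if and only if the density of states exists on $I$, $I\subset\supp\mu$, and
\begin{equation}\label{sym}
\lim_{h\downarrow0}\frac{\mu([x,x+h])}{\mu([x-h,x])}=1\qquad\text{uniformly on compact subsets of }I.
\end{equation}
In that case $\rho$ is real analytic and, uniformly on compact subsets of $I$,
\begin{equation}\label{chr}
K_n(x,x)\,\mu([x,x+\tfrac1n])\to\rho(x).
\end{equation}
\end{theorem}

\begin{remarks}
1. Under the hypotheses of Theorem~\ref{TLS}, $\mu$ is absolutely continuous on $(-2,2)$ with a continuous positive weight \cite{MN}. So Theorem~\ref{TA} contains Theorem~\ref{TLS} and the uniform results quoted above. Condition \eqref{sym} also allows vanishing weights, unbounded weights, and purely singular measures \cite{Ca}. Singular measures with clock behavior were first found by Breuer \cite{Br}.

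2. Open Question 11.1 of \cite{LS} asks whether a smooth positive weight on $I$ gives clock behavior. It does exactly when the density of states exists on $I$.

3. Theorem~\ref{Tsol} gives an equivalent criterion in terms of solutions of \eqref{rec}.
\end{remarks}

The necessity of \eqref{sym} comes from a statement in which no scale is prescribed, and in which $F$ may be a single point.

\begin{theorem}\label{TB}
There is quasi-clock behavior on a compact set $F$ if and only if $\mu$ is flat on $F$.
\end{theorem}

The new part is ``only if.'' Mastroianni--Totik \cite{MT} characterized doubling weights by comparable spacing of zeros together with comparability of adjacent Christoffel numbers (see \cite{Va} for local spacing bounds, and \cite[Sect.~3]{Lu2} for earlier links between zeros and universality). In Theorem~\ref{TB} nothing is assumed about the Christoffel numbers.

Our third theorem identifies the scale at almost every point where the zeros are equally spaced.

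\begin{theorem}\label{TC}
Let $\Sigma$ be the set of points at which $\mu$ is flat. There is $\Sigma_0\subset\Sigma$, with $\Sigma\setminus\Sigma_0$ of Lebesgue measure zero, having the following property. If $\nu_n\to\nu$ along some subsequence and $x\in\Sigma_0$, then $\rho(x)=\nu'(x)$ exists, $0<\rho(x)<\infty$, and \eqref{clock} and \eqref{chr} hold along that subsequence.

In particular, if the density of states exists, then for Lebesgue a.e.\ $x$ there is strong clock behavior at $x$ if and only if $\mu$ is flat at $x$.
\end{theorem}

\begin{corollary}\label{CD}
For every $\mu$ and Lebesgue a.e.\ $x$ with $w(x)>0$:
\begin{enumerate}
\item[(a)] $nh_n(x)$ is bounded away from $0$ and $\infty$ for large $n$, and every solution $v$ of \eqref{rec} for $k\ge1$ obeys $\sup_n\frac1n\sum_{k<n}|v_k|^2<\infty$.
\item[(b)] If the density of states exists, then \eqref{MNT} holds and there is strong clock behavior at $x$.
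\end{enumerate}
\end{corollary}

\begin{remarks}
1. Part (b) removes the local Szeg\H{o} condition from the a.e.\ theorems of \cite{MNT,To00,Fi,Si,To09}, and ergodicity from those of \cite{ALS}. It covers every regular measure, even if the support contains no interval. Its only hypothesis is needed to state the conclusion.

2. The bound on solutions in (a) was proved with $\liminf$ in place of $\sup$ in \cite{LS99}. Without the averaging it is false, by Avila's counterexample to the Schr\"odinger conjecture \cite{Av}.

3. The exceptional set cannot be omitted. It may contain Lebesgue points at which $w>0$; see Example~\ref{Eleb}.
\end{remarks}

Two ideas drive the proofs. For necessity, we compare two degrees whose spacings have an irrational ratio. Their zeros can then coincide only once in the limit, which keeps a rescaled Green's function from degenerating. For the scale, we prove a polynomial inequality on arbitrary sets of positive measure (Lemma~\ref{Lkey}). It takes the place of the Szeg\H{o} function.

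Sections~\ref{s2} and \ref{s3} prove the two halves of Theorem~\ref{TB}. Section~\ref{s4} contains the a priori bound on $K_n$, and Section~\ref{s5} uses it to prove Theorems~\ref{TA} and \ref{TC}. Section~\ref{s6} returns to the Jacobi parameters and gives examples. The standard results we quote are stated in the Appendix.

\section{Equal Spacing via Canonical Systems}\label{s2}

Here we show that flatness implies quasi-clock behavior. At one point this is in \cite{ELW}. We need uniformity in $x$, and we get it from the rescaling argument of \cite{ELS}.

\begin{lemma}\label{Lm}
Let $\mu$ be flat on $F$. As $h\downarrow0$, uniformly in $x\in F$ and locally uniformly in $\zeta\in\C_+$,
\begin{equation}\label{mlim}
\frac{h\Ima m(x+h\zeta)}{\mu([x,x+h])}\to\pi,\qquad
\frac{m(x+h\zeta)-\Rea m(x+ih)}{\Ima m(x+ih)}\to i.
\end{equation}
\end{lemma}

\begin{proof}
The measures $\mu_{x,h}(B)=\mu(x+hB)/\mu([x,x+h])$ tend vaguely to Lebesgue measure. For some $h_0>0$ and all $h\le h_0$, we have $\mu([x-2h,x+2h])\le3\mu([x-h,x+h])$. Also $\mu([x-h_0,x+h_0])$ is bounded below on $F$. So $\mu_{x,h}([-R,R])\le CR^{\log_23}$ for all $R\ge1$ and small $h$. Since $\log_23<2$, the Poisson integrals of $\mu_{x,h}$ converge, which is the first limit. The second function is analytic, equals $i$ at $\zeta=i$, and has imaginary part tending to $1$.
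\end{proof}

Fix $x,\alpha\in\R$ and $h,\beta>0$. With $q_k$ the second kind polynomials, put
\[
e_k(\zeta)=\sqrt h\begin{pmatrix}\beta^{1/2}p_k\\ \beta^{-1/2}(q_k+\alpha p_k)\end{pmatrix}(x+h\zeta),\qquad e_k=e_k(0),\qquad t_n=\sum_{k<n}|e_k|^2.
\]
By \eqref{wr}, $|e_k||e_{k-1}|\ge h/A$, so
\begin{equation}\label{tn}
t_n\ge(n-1)h/A.
\end{equation}
Let $H(t)=e_ke_k^T/|e_k|^2$ on $[t_k,t_{k+1})$, and let $Y$ solve the canonical system \eqref{can}. On this interval $e_k^TY(t,\zeta)$ is constant. It equals $e_k(\zeta)^T$, because both sequences solve
\[
r_k=e_k^T+\zeta\sum_{l<k}(e_k^T\cJ e_l)\,r_l.
\]
For $e_k(\zeta)^T$ this is variation of parameters, as in \cite[Sect.~2]{LS}. Since $q_k+mp_k\in\ell^2$, it follows that $m_H(\zeta)=(m(x+h\zeta)-\alpha)/\beta$. Also, $h\beta K_n(x+h\zeta,x+h\omega)$ is the upper left entry of
\begin{equation}\label{ker}
\int_0^{t_n}Y(t,\omega)^*H(t)Y(t,\zeta)\,dt=\frac{Y(t_n,\omega)^*\cJ Y(t_n,\zeta)-\cJ}{\bar\omega-\zeta}.
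\end{equation}

\begin{lemma}\label{Lcan}
Suppose that $t_n=2\pi$ and $H\to\frac12\one$ along a sequence of parameters $(n,x,h,\alpha,\beta)$. Then
\begin{equation}\label{sine0}
h\beta K_n(x+h\zeta,x+h\omega)\to\frac{\sin\pi(\zeta-\bar\omega)}{\zeta-\bar\omega}
\end{equation}
locally uniformly on $\C^2$, and $(x_{n,j+1}-x_{n,j})/h\to1$ for each $j$.
\end{lemma}

\begin{proof}
\eqref{sine0} follows from \eqref{ker} and part (c) of the Appendix. The rest is the Freud--Levin argument \cite{Fr,LL}. By \eqref{sine0}, $K_n(\cdot,x)$ has a real zero at $x+h+o(h)$. If $p_n(x)\ne0$, the CD formula shows that $g_n=-p_{n-1}/(a_np_n)$ takes the same value there as at $x$, so it has a pole in between. Thus $p_n$ has a zero $x'\in[x,x+2h]$. Its other zeros are exactly those of $K_n(\cdot,x')$, and Hurwitz's theorem locates them.
\end{proof}

\begin{theorem}\label{Tsuff}
If $\mu$ is flat on $F$, there is quasi-clock behavior on $F$. Uniformly in $x\in F$, we have $nh_n\le2\pi A+o(1)$ and, locally uniformly on $\C^2$,
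\begin{equation}\label{sine}
\mu([x,x+h_n])\,K_n(x+h_n\zeta,x+h_n\omega)\to\frac{\sin\pi(\zeta-\bar\omega)}{\pi(\zeta-\bar\omega)}.
\end{equation}
\end{theorem}

\begin{proof}
Take $\alpha+i\beta=m(x+ih)$. By Lemma~\ref{Lm}, $H\to\frac12\one$ along any sequence with $x\in F$ and $h\to0$. For fixed $n$ and $x$, $t_n$ is continuous in $h$. It is less than $2\pi$ for small $h$: otherwise $Y(2\pi,\cdot)$ would be a polynomial of degree at most $n$ along a sequence $h\to0$, and could not tend to $\exp(\pi\zeta\cJ)$. By \eqref{tn}, some $h\le2\pi A/(n-1)$ gives $t_n=2\pi$.

With this $h$, Lemma~\ref{Lcan} applies along any sequence with $x\in F$ and $n\to\infty$. In particular $h_n/h\to1$, and \eqref{mlim} turns \eqref{sine0} into \eqref{sine}.
\end{proof}

\section{Flatness via Green's Functions}\label{s3}

This section completes the proof of Theorem~\ref{TB} by showing:

\begin{theorem}\label{Tnec}
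If there is quasi-clock behavior on $F$, then $\mu$ is flat on $F$.
\end{theorem}

Assume quasi-clock behavior on $F$. Then, uniformly in $x\in F$,
\begin{equation}\label{hn}
h_n\to0,\qquad h_{n+1}/h_n\to1,\qquad h_n\le4h_k\quad(n\ge k,\ k\text{ large}).
\end{equation}
The first holds because all zeros lie in a bounded set. For the second, interlacing puts exactly $2j$ zeros of $p_{n+1}$ in $(x_{n,-j},x_{n,j})$, and $j$ is arbitrary. For the third, if $n>k$, then $p_n$ has zeros in both $(x_{k,-1},x_{k,0})$ and $(x_{k,1},x_{k,2})$.

We prove uniform statements by taking an arbitrary sequence $(n,x)$, with $n\to\infty$ and $x\in F$, and passing to subsequences. Given a scale $h$, write $f^\sharp(\zeta)=f(x+h\zeta)$. If $f(\zeta)=\sum c_j/(\zeta_j-\zeta)$ with real $\zeta_j$, we call $c_j$ the \emph{mass} of $f$ at $\zeta_j$. Suppose $\sum|c_j|/(1+\zeta_j^2)\le1$, and $|f(\eta)|\le1$ at a point $\eta$ that stays bounded and away from the $\zeta_j$. The identity
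\[
f(\zeta)=f(\eta)+(\zeta-\eta)\sum_j\frac{c_j}{(\zeta_j-\zeta)(\zeta_j-\eta)}
\]
then gives
\begin{equation}\label{normal}
|f(\zeta)|\le\frac{C(1+|\zeta|^2)}{\min(1,\dist(\zeta,\{\zeta_j\}))}.
\end{equation}

Consider degrees $n<N$ with
\begin{equation}\label{pair}
n\to\infty,\qquad h_n/h_N\to\sqrt2,
\end{equation}
and let $h$ be $h_n$ or $h_N$. Along a subsequence, the zeros of $p_n^\sharp$ and $p_N^\sharp$ converge to two-sided arithmetic progressions $\Lambda$ and $\Lambda'$. These have at most one common point. With $\xi$ running over the zeros of $p_N$ and $\lambda_\xi=K_N(\xi,\xi)^{-1}$, let
\[
G(z)=\sum_\xi\frac{\lambda_\xi\,p_n(\xi)^2}{\xi-z}.
\]
This is the $(n+1,n+1)$ entry of $(J_N-z)^{-1}$, where $J_N$ is the truncated Jacobi matrix. Deleting site $n+1$ leaves $J_n$ and a lower block, and the Schur complement formula gives
\begin{equation}\label{schur}
-1/G(z)=z-b_{n+1}+a_n^2g_n(z)+a_{n+1}^2g^+(z),
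\end{equation}
where $g^+$ is the first diagonal entry of the resolvent of the lower block. Thus $G$ vanishes at the zeros of $p_n$. A common pole of $g_n$ and $g^+$ is a zero of $p_N$, since a combination of the two block eigenvectors is then an eigenvector of $J_N$.

\begin{lemma}\label{LG}
Along a subsequence, $\hat G=G^\sharp/|G^\sharp(i)|$ converges locally uniformly on $\C\setminus\Lambda'$ to a meromorphic function $G_\infty$. It has infinitely many poles, and a simple zero at each point of $\Lambda\setminus\Lambda'$.
\end{lemma}

\begin{proof}
Convergence follows from \eqref{normal} with $\eta=i$. The limit vanishes on $\Lambda\setminus\Lambda'$ and has modulus $1$ at $i$, so it is a nonconstant Herglotz function. Its derivative is therefore positive between its poles, and there is a pole between any two zeros.
\end{proof}

Take $h=h_n$, and let $r_{n,j}$ be the mass of $g_n^\sharp/\Ima g_n^\sharp(i)$ at the pole coming from $x_{n,j}$. By \eqref{diag},
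\begin{equation}\label{rnj}
r_{n,j}=\frac{K_n(x_{n,j},x_{n,j})}{K_n(x+ih_n,x+ih_n)}\cdot\frac{|p_n(x+ih_n)|^2}{h_n^2\,p_n'(x_{n,j})^2}.
\end{equation}

\begin{lemma}\label{Lvis}
Every sequence $(n,x)$ has a subsequence along which $\liminf r_{n,j}>0$ for all $j$, with at most one exception.
\end{lemma}

\begin{proof}
Let $N$ be the least index above $n$ with $h_N\le h_n/\sqrt2$. By \eqref{hn}, \eqref{pair} holds. Put $\hat g=a_n^2|G^\sharp(i)|\,g_n^\sharp$. By \eqref{schur}, $\Ima\hat g(i)\le\Ima(-1/\hat G(i))\le1$, so $r_{n,j}$ is at least the corresponding mass of $\hat g$. Suppose that the pole tends to $\eta\in\Lambda\setminus\Lambda'$. Then it is eventually not a pole of $(g^+)^\sharp$, so the mass of $\hat g$ there equals that of $-1/\hat G$. This tends to $1/G_\infty'(\eta)>0$.
\end{proof}

The zeros near $x$ determine $p_n$ only up to the factor
\[
E_n(z)=\frac{p_n(z)}{\sin(\pi(z-x_{n,0})/h_n)}.
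\]
For large $n$, this is analytic and zero free in $|z-x|\le\frac34h_n$. We show next that it is asymptotically constant.

\begin{lemma}\label{Lgauge}
Under \eqref{pair}, $h_N(E_N'/E_N-E_n'/E_n)\to0$ uniformly in $|z-x|\le\frac12h_N$.
\end{lemma}

\begin{proof}
Take $h=h_N$. By partial fractions and \eqref{diag},
\[
X(z):=-\frac{p_n(z)}{a_Np_N(z)}=\sum_\xi\frac{\lambda_\xi\,p_n(\xi)p_{N-1}(\xi)}{\xi-z}.
\]
Let $\hat X=(|G^\sharp(i)|\Ima g_N^\sharp(i))^{-1/2}X^\sharp$. Up to sign, its masses $c_j$ are the geometric means of those of $\hat G$ and $g_N^\sharp/\Ima g_N^\sharp(i)$. So $\sum|c_j|/(1+\zeta_j^2)\le1$ by Cauchy--Schwarz. We apply \eqref{normal}, with $\eta$ a zero of $p_n^\sharp$ tending to a point of $\Lambda\setminus\Lambda'$. Along a subsequence, $\hat X$ converges off $\Lambda'$ to a meromorphic $X_\infty$ with the same bound. By Lemma~\ref{LG}, and Lemma~\ref{Lvis} applied to $N$, some $c_j$ has a nonzero limit. Hence $X_\infty\not\equiv0$.

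Let $s_1,s_2$ be the limits of the rescaled sines in $E_n,E_N$. Their zero sets are $\Lambda,\Lambda'$. By the argument principle, $f=X_\infty s_2/s_1$ is entire and zero free, and it is real on $\R$. Outside the disks of radius $\frac18$ about the points of $\Lambda\cup\Lambda'$,
\[
|f(\zeta)|\le C(1+|\zeta|^2)e^{\pi|\Ima\zeta|}.
\]
The disks form clusters of at most two, so the maximum principle extends the bound to $\C$. Thus $f=\pm e^{a+b\zeta}$ with $a,b$ real, and the bound on $\R$ forces $b=0$.

Therefore constant multiples of $E_n^\sharp/E_N^\sharp$ tend to $1$ off $\Lambda\cup\Lambda'$. By the maximum principle they do so locally uniformly in $|\zeta|<\frac34$. Now take logarithmic derivatives.
\end{proof}

\begin{proposition}\label{Psin}
Let $\theta_n=(x_{n,0}-x)/h_n$. Uniformly in $x\in F$ and locally uniformly in $\zeta\in\C$,
\[
p_n(x+h_n\zeta)/E_n(x)-\sin\pi(\zeta-\theta_n)\to0.
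\]
\end{proposition}

\begin{proof}
Let $\eta_N$ be the supremum of $h_N|E_N'(z)/E_N(z)|$ over $x\in F$ and $|z-x|\le\frac12h_N$. For large $N$ it is finite, being at most $CN$. Given $N$ and $x$, let $n$ be the largest index below $N$ with $h_n\ge\sqrt2h_N$. Each fixed $h_k$ is bounded below on $F$. So \eqref{hn} shows that $n$ exists for large $N$ and that \eqref{pair} holds uniformly in $x$. By Lemma~\ref{Lgauge},
\[
\eta_N\le2^{-1/2}\max_{k(N)\le n<N}\eta_n+o(1),\qquad\text{where }k(N)\to\infty.
\]
By induction $\eta_N$ is bounded, and taking the $\limsup$ gives $\eta_N\to0$. This proves the claim for $|\zeta|\le\frac12$. The Laguerre--P\'olya theorem extends it to $\C$.
\end{proof}

\begin{proposition}\label{Pcot}
Let $\lambda_{n,j}=K_n(x_{n,j},x_{n,j})^{-1}$. For each $j$, $\lambda_{n,j}/\lambda_{n,0}\to1$ uniformly in $x\in F$.
\end{proposition}

\begin{proof}
For $k<n$, let $f_k(\zeta)=p_k(x+h_n\zeta)/|p_k(x+ih_n)|$. We claim that, for any choice of $k=k(n)<n$, a subsequence of $f_k$ converges locally uniformly to a solution of $f''=-cf$ for some constant $c$.

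We may suppose $k\to\infty$ or $k$ is constant. In both cases $f_k(\zeta)=\pm\varphi(\eps\zeta)/|\varphi(i\eps)|$, where $\varphi$ converges to a real entire function with only simple zeros. In the first case take $\varphi(\zeta)=p_k(x+h_k\zeta)/E_k(x)$ and $\eps=h_n/h_k\le4$. In the second take $\varphi(\zeta)=p_k(x+\zeta)$ and $\eps=h_n$. If $\eps$ has a positive limit, the claim follows from Proposition~\ref{Psin}. If $\eps\to0$, then $\varphi(\eps\zeta)=\varphi(0)+\eps\varphi'(0)\zeta+O(\eps^2)$ and $|\varphi(0)+i\eps\varphi'(0)|\ge\eps/C$. So $f_k$ has an affine limit point. This proves the claim.

Consequently, the $f_k$ are locally uniformly bounded, and
\[
\max_{k<n}|f_k''(\zeta)f_k(\omega)-f_k(\zeta)f_k''(\omega)|\to0.
\]
The function $K_n(x+h_n\zeta,x+h_n\bar\omega)/K_n(x+ih_n,x+ih_n)$ is a convex combination of the products $f_k(\zeta)f_k(\omega)$. Along a subsequence it therefore converges to an entire function $L$ with $\partial_\zeta^2L=\partial_\omega^2L$. By d'Alembert's formula,
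\[
L(\zeta,\omega)=\phi(\zeta-\omega)+\psi(\zeta+\omega).
\]
We may suppose $\theta_n\to\theta$. Since $K_n$ vanishes at pairs of distinct zeros of $p_n$, we have $L(\theta+j+1,\theta+j-1)=0$, that is, $\psi(2\theta+2j)=-\phi(2)$. Hence
\[
L(\theta+j,\theta+j)=\phi(0)-\phi(2)\qquad\text{for all }j.
\]
The second factor in \eqref{rnj} is bounded by Proposition~\ref{Psin}. So Lemma~\ref{Lvis} shows that this common value is not zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tnec}]
Fix $a<b$ and a large $R$. Given $x\in F$ and small $h$, let $n$ be the least index, beyond a fixed large one, with $h_n\le h/R$. As $h\downarrow0$, we have $n\to\infty$ and $h/h_n\to R$ uniformly in $x$. By quasi-clock behavior, Proposition~\ref{Pcot}, and \eqref{MS},
\[
\bigl|\lambda_{n,0}^{-1}\,\mu([x+ah,x+bh])-(b-a)R\bigr|\le5
\]
for all small $h$. Divide by the case $a=0$, $b=1$, and let $R\to\infty$.
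\end{proof}

\section{A Priori Bounds via Potential Theory}\label{s4}

To find the size of $h_n$ we move off the real axis. For $z=t+iy\in\C_+$, let
\[
S_n(z)=y\,\Ima m(z)\,K_n(z,z).
\]
The aim of this section is the bound $\log S_n\le Cny$ in Theorem~\ref{Tapriori}.

\begin{lemma}\label{LS}
$S_n(t+iy)$ increases with $y$, $\log S_n$ is superharmonic, $\log(S_n/y^2)$ is subharmonic, and
\begin{equation}\label{low}
S_n(z)\ge\Bigl(\frac{(n-1)y}{2A}\Bigr)^2.
\end{equation}
If $\mu$ is flat on $F$, then uniformly in $x\in F$ and locally uniformly in $s>0$,
\begin{equation}\label{sinh}
S_n(x+ish_n)\to\tfrac12\sinh2\pi s.
\end{equation}
\end{lemma}

\begin{proof}
$y\Ima m$ and each $|p_k|$ increase with $y$. By \eqref{diag},
\begin{equation}\label{fact}
S_n=|a_np_n|^2\,\Ima g_n\,\Ima m,
\end{equation}
and the logarithm of a positive harmonic function is superharmonic. Next, $S_n/y^2=K_n(z,z)\int|u-z|^{-2}d\mu(u)$ is a product of squared norms of vector-valued analytic functions, so its logarithm is subharmonic.

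For \eqref{low} we sum the Wronskian, as in \cite{LS99}. The sequence $u_k=q_k+mp_k$ has $\sum|u_k|^2\le\Ima m/y$ by \eqref{wr} and Bessel's inequality. Also $a_k(u_kp_{k-1}-u_{k-1}p_k)=1$. Summing over $1\le k<n$ gives $(n-1)/A\le2(K_n(z,z)\Ima m/y)^{1/2}$. Finally, \eqref{sinh} follows from \eqref{mlim} and \eqref{sine}.
\end{proof}

The next inequality is the heart of the matter.

\begin{lemma}\label{Lkey}
Let $\sigma$ be a compactly supported probability measure with bounded density and with $m$-function $m_\sigma$. Suppose that
\begin{equation}\label{V}
V(z)=c+\int\log|z-u|\,d\sigma(u)\ge0\qquad\text{on }\C.
\end{equation}
Then every real polynomial $Q$ of degree at most $N-2$ obeys
\begin{equation}\label{key}
|Q(z)|\le\frac{6\,e^{2NV(z)}}{Ny^2|m_\sigma(z)|^2}\int|Q|\,d\sigma,\qquad z=t+iy\in\C_+.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Phi(z)=\exp(-c-\int\log(z-u)\,d\sigma(u))$ on $\C_+$. Then $|\Phi|=e^{-V}\le1$ and $\Phi'/\Phi=m_\sigma$. Suppose $Q\not\equiv0$ and put $f_N=Q\Phi^N$. We have $\Delta|f_N|=|f_N||f_N'/f_N|^2$ off the zeros, and $|\nabla|f_N||$ is bounded near them. Moreover $f_N'=O(|z|^{-3})$ at infinity. For small $\eps>0$, Green's formula and $\partial_yV=\Ima m_\sigma$ give
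\[
\iint_{y>\eps}|f_N|\Bigl|\frac{f_N'}{f_N}\Bigr|^2
=\int_\R\bigl(N|f_N|\Ima m_\sigma-e^{-NV}\partial_y|Q|\bigr)(t+i\eps)\,dt.
\]
Since $Q$ is real, $\partial_y|Q|(t+i\eps)\to0$ as $\eps\downarrow0$ whenever $Q(t)\ne0$. So the second term disappears by dominated convergence. The function $|f_N|=|Q|e^{-NV}$ is bounded and uniformly continuous on $\overline{\C_+}$, so the first term tends to $\pi N\int|f_N|\,d\sigma$. Thus
\[
\iint_{\C_+}|f_N|\Bigl|\frac{f_N'}{f_N}\Bigr|^2\le\pi N\int|Q|\,d\sigma.
\]
We use this for both $N$ and $2N$. Since $Nm_\sigma=f_{2N}'/f_{2N}-f_N'/f_N$ and $|f_{2N}|\le|f_N|$,
\[
N^2\iint_{\C_+}|f_{2N}\,m_\sigma^2|\le2(2\pi N+\pi N)\int|Q|\,d\sigma.
\]
The mean value inequality for $f_{2N}m_\sigma^2$ on the disk of radius $y$ about $z$ gives \eqref{key}.
\end{proof}

For a compact set $F_0\subset\R$, let
\[
\Omega(F_0)=\{t+iy:\ 0<y\le1,\ \dist(t,F_0)\le y\}.
\]

\begin{definition}
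A compact subset $F_0$ of a compact set $F$ is \emph{admissible} if there are $\sigma$ and $V$ as in Lemma~\ref{Lkey}, with $\supp\sigma\subset F$, such that
\begin{equation}\label{adm}
V(z)\le Cy,\qquad|m_\sigma(z)|\ge1/C\qquad\text{on }\Omega(F_0).
\end{equation}
\end{definition}

\begin{lemma}\label{Ladm}
{\rm(a)} If $F$ is an interval, every nondegenerate compact interval in its interior is admissible.

{\rm(b)} Every compact $F$ is, up to a Lebesgue null set, a countable union of admissible subsets.
\end{lemma}

\begin{proof}
(a) Let $\sigma$ and $V$ be the averages, over $0<r<r_0$, of the equilibrium measures and Green's functions of the intervals $F_0+[-r,r]\subset F$. The density of $\sigma$ is bounded, and it is bounded below near $F_0$. Also $V=0$ on $F_0$. Since $\partial_yV=\Ima m_\sigma$, we get $V\le Cy$ and $\Ima m_\sigma\ge1/C$ for $t\in F_0$ and $y\le1$. Harnack's inequality extends both bounds to $\Omega(F_0)$.

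(b) Suppose $|F|>0$ and take $M>1/|F|$. We use the constrained equilibrium problem of Rakhmanov \cite{Ra} and Dragnev--Saff \cite{DS}. Minimize the logarithmic energy of $d\sigma=f\,dx$ subject to $0\le f\le M\chi_F$ and $\int f=1$. A minimizer exists, since this set is weakly compact in $L^2(F)$ and the kernel is Hilbert--Schmidt.

Let $U(z)=-\int\log|z-u|\,d\sigma(u)$, a continuous function, and let $c$ be its maximum on $\supp\sigma$. By the maximum principle, $V=c-U\ge0$ on $\C$. We have $U\ge c$ a.e.\ on $F\cap\{f<M\}$. Otherwise we could lower the energy by moving a little mass there from points where $U$ is close to $c$. So $V=0$ on $F$ outside a set of measure at most $|\{f=M\}|\le1/M$.

For $k\ge1$, let $F_k$ consist of those $x\in F$ such that $V(x)=0$ and $1/k\le|m_\sigma|\le k$ on $\Omega(\{x\})$. This set is compact. It is admissible because $|\nabla V|=|m_\sigma|$. Since $m_\sigma$ has finite nonzero nontangential limits a.e., the $F_k$ cover almost all of $F\cap\{V=0\}$. Now let $M\to\infty$ through the integers.
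\end{proof}

\begin{theorem}\label{Tapriori}
Let $\mu$ be flat on $F$ and let $F_0\subset F$ be admissible. There is $C$ such that, for all large $n$,
\begin{equation}\label{up}
\log S_n(z)\le Cny\qquad\text{for }z\in\Omega(F_0),\ y\ge1/n.
\end{equation}
\end{theorem}

\begin{proof}
Fix such a $z=t+iy$. Constants will not depend on $z$ or $n$. With $\xi$ running over the zeros of $p_n$, put $Z=\sum_\xi y^2/|z-\xi|^2$. We show that $S_n(z)$ is at least exponential in $Z$, but at most quadratic in $Z$ apart from a factor $e^{Cny}$.

Let $z'=t+iy/2$. Then $|z'-\xi|^2/|z-\xi|^2=1-\frac34y^2/|z-\xi|^2$. By \eqref{fact}, Harnack's inequality, and \eqref{low},
\begin{equation}\label{Z1}
S_n(z)\ge\tfrac14e^{3Z/4}S_n(z')\ge C^{-1}e^{3Z/4}.
\end{equation}

For $x\in F$, Theorem~\ref{Tsuff} and \eqref{mlim} give $h_n(x)\le Cy$ and $h_n\Ima m(x+ih_n)K_n(x,x)\le C$. Harnack's inequality gives
\[
\Ima m(z)\le\frac{|z-x+ih_n|^2}{yh_n}\,\Ima m(x+ih_n).
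\]
Therefore
\begin{equation}\label{Z2}
y\Ima m(z)\,K_n(x,x)\le C|z-x|^2/h_n(x)^2,\qquad x\in F.
\end{equation}
Between consecutive zeros of $p_n$, $h_n$ equals the length of the gap, and gaps that meet $F$ have length at most $Cy$. Summing over these gaps,
\begin{equation}\label{Z3}
\int_F\frac{y^2}{|z-x|^2}\,\frac{dx}{h_n(x)}\le CZ.
\end{equation}

We localize with a Dirichlet type polynomial. Let $\ell=1+\operatorname{diam}F$, let $k$ be an odd integer in $[\ell/y,\ell/y+2]$, and put
\[
D(x)=\frac{T_k((x-t)/\ell)}{k(x-t)/\ell},
\]
where $T_k$ is the Chebyshev polynomial. On $F$ we have $|D(x)|\le\min(1,y/|x-t|)\le\sqrt2\,y/|z-x|$. Since $D$ has only real zeros, $|D(z)|\ge|D(t)|=1$.

There is a real polynomial $P$ of degree less than $n$ with $\|P\|_{L^2(\mu)}\le1$ and $|P(z)|^2\ge\frac14K_n(z,z)$. Indeed, take the real or the imaginary parts of the coefficients of $K_n(\cdot,z)/K_n(z,z)^{1/2}$. Let $Q=(y\Ima m(z))^{1/2}PD^3$. Since $P(x)^2\le K_n(x,x)$, \eqref{Z2} and \eqref{Z3} give $\int_F|Q|\,dx\le CyZ$. Apply Lemma~\ref{Lkey} with $N=\lceil(3\ell+5)n\rceil$. By \eqref{adm} and $Ny\ge1$,
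\[
\tfrac12S_n(z)^{1/2}\le|Q(z)|\le Ce^{Cny}Z.
\]
By \eqref{Z1}, $Z\le C+\frac43\log S_n(z)$. Hence $S_n(z)\le Ce^{Cny}$, which is \eqref{up} because $ny\ge1$.
\end{proof}

\section{Clock Theorems}\label{s5}

We now use the maximum principle to carry the convergence of $\nu_n$ down to height $1/n$. Given a compact set $F_0$, let $d(t)=\dist(t,F_0)$. For $0<\delta\le1$, define the Marcinkiewicz integral (see \cite[Ch.~I]{St})
\[
M_\delta(x)=\int_\R\frac{\min(d(t),\delta)}{(t-x)^2}\,dt.
\]
If $d(t)>0$, then $\int_{F_0}(t-x)^{-2}dx\le\min(2/d(t),|F_0|/d(t)^2)$. So $M_1$ is integrable over $F_0$, and hence finite a.e.\ on $F_0$. It is also finite in the interior of $F_0$. Wherever it is finite, $M_\delta(x)\to0$ as $\delta\downarrow0$.

\begin{theorem}\label{Tscale}
Let $\mu$ be flat on $F$, let $F_0\subset F$ be admissible, and let $\nu_n\to\nu$ along a subsequence.
\begin{enumerate}
\item[(a)] If $x\in F_0$ and $M_1(x)<\infty$, then $\rho(x)=\nu'(x)$ exists in $(0,\infty)$, and $n\rho(x)h_n(x)\to1$ along the subsequence.
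\item[(b)] If $F_0$ is an interval, then in its interior $d\nu=\rho\,dx$, $\rho$ is real analytic, and the convergence in {\rm(a)} is locally uniform.
\end{enumerate}
\end{theorem}

\begin{proof}
All limits in $n$ are along the subsequence. By \eqref{fact}, locally uniformly in $\C_+$,
\[
\frac1{2n}\log S_n(z)=c_n+\int\log|z-u|\,d\nu_n(u)+O\Bigl(\frac1n\Bigr),
\]
where $c_n=-\frac1n\log(a_1\cdots a_{n-1})$. By \eqref{low} and \eqref{up}, $c_n$ is bounded. For any limit point $c$, the function $\gamma(z)=c+\int\log|z-u|\,d\nu(u)$ obeys
\begin{equation}\label{gam}
\gamma\ge0\text{ on }\C_+,\qquad\gamma\le Cy\text{ on }\Omega(F_0).
\end{equation}
These inequalities determine $c$. So $\frac1{2n}\log S_n\to\gamma$ locally uniformly.

Since $\gamma$ is positive and harmonic with logarithmic growth, $\gamma(z)=\int y|z-u|^{-2}d\tau(u)$ for a positive measure $\tau\ne0$. For $x\in F_0$, \eqref{gam} and monotone convergence give
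\begin{equation}\label{rho}
\lim_{y\downarrow0}\frac{\gamma(x+iy)}y=\int\frac{d\tau(u)}{(u-x)^2}=:\pi\rho(x)\in(0,\infty).
\end{equation}
By dominated convergence, $\partial_y\gamma(x+iy)$ has the same limit. But $\partial_y\gamma$ is $\pi$ times the Poisson integral of $\nu$, so $\nu'(x)=\rho(x)$ by Loomis's theorem. In case (b), $\gamma$ extends harmonically across the interior of $F_0$ by reflection. There, \eqref{rho} is locally uniform, $\rho$ is real analytic, and $d\nu=\rho\,dx$.

Now consider
\[
v_n^+=\log S_n-2\log(ny)-2n\gamma,\qquad v_n^-=2n\gamma-\log S_n.
\]
Both are subharmonic by Lemma~\ref{LS}, and both are $o(n)$ on compact subsets of $\C_+$. By \eqref{low}, \eqref{up}, and \eqref{gam}, there is $C_1$ with $v_n^\pm\le C_1ny$ on $\Omega(F_0)\cap\{y\ge1/n\}$.

Let $U_\delta$ be the Poisson integral of $\min(d,\delta)$. If $0<d(t)\le\delta$, then $\min(d,\delta)\ge d(t)/2$ within distance $d(t)/2$ of $t$. Hence $U_\delta(t+id(t))\ge\pi^{-1}\arctan(\frac12)\,d(t)\ge d(t)/8$. We claim that, on the bounded open set $\{\max(d(t),1/n)<y<\delta\}$,
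\begin{equation}\label{maxp}
v_n^\pm\le C_1+8C_1nU_\delta+\eps_nny,
\end{equation}
where $0\le\eps_n\to0$ for fixed $\delta$. Indeed, the three terms on the right are nonnegative and harmonic. They dominate $v_n^\pm$ on the parts of the boundary where $y=1/n$, $y=d(t)$, and $y=\delta$, respectively.

Let $x_n=x$ in case (a). In case (b), let $x_n$ be any sequence tending to an interior point $x$. Fix $s>1$. Then $nU_\delta(x_n+is/n)\le sM_\delta(x_n)/\pi$, and $M_\delta(x_n)\to M_\delta(x)$. Letting $n\to\infty$ and then $\delta\downarrow0$ in \eqref{maxp}, we find $\limsup v_n^\pm(x_n+is/n)\le C_1$. By \eqref{rho}, this gives
\begin{equation}\label{match}
\limsup_n\bigl|\log S_n(x_n+is/n)-2\pi\rho(x)s\bigr|\le C_1+2\log s.
\end{equation}

Let $\kappa$ be a limit point of $1/(nh_n(x_n))$. It is positive by Theorem~\ref{Tsuff}. It is finite, since otherwise \eqref{sinh} and the monotonicity of $S_n$ would contradict \eqref{match}. So \eqref{sinh} and \eqref{match} yield
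\[
\bigl|\log(\tfrac12\sinh2\pi\kappa s)-2\pi\rho(x)s\bigr|\le C_1+2\log s\qquad(s>1).
\]
Letting $s\to\infty$ gives $\kappa=\rho(x)$.
\end{proof}

By Theorem~\ref{Tsuff} and \eqref{flat}, the limit $n\rho h_n\to1$ implies both \eqref{clock} and \eqref{chr}, with the same uniformity.

\begin{proof}[Proof of Theorem~\ref{TA}]
Uniform clock behavior implies that the density of states exists on $I$. It also implies quasi-clock behavior on compact subsets, so Theorem~\ref{Tnec} gives $I\subset\supp\mu$ and \eqref{sym}.

Conversely, \eqref{sym} excludes atoms in $I$. Applied to chains of adjacent intervals of length $h/k$, it gives \eqref{flat} for rational $a,b$, and hence for all $a,b$. So $\mu$ is flat on every compact subinterval of $I$. Every subsequence has a further subsequence along which $\nu_n$ converges, and Lemma~\ref{Ladm}(a) and Theorem~\ref{Tscale}(b) apply to it. The resulting $\rho$ does not depend on the subsequence, since the density of states exists on $I$.
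\end{proof}

\begin{proof}[Proof of Theorem~\ref{TC}]
By monotonicity, \eqref{flat} need only be tested for rational $a,b,h$. So $\Sigma$ is a Borel set. By Egorov's theorem it is, up to a null set, a countable union of compact sets on which $\mu$ is flat. Apply Lemma~\ref{Ladm}(b) to each of them, and keep the points of each admissible set at which its Marcinkiewicz integral is finite. The union $\Sigma_0$ has full measure in $\Sigma$ and does not depend on any subsequence. Theorem~\ref{Tscale}(a) gives the first assertion. The second then follows from Theorem~\ref{Tnec}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{CD}]
By Lebesgue's differentiation theorem, at a.e.\ $x$ with $w(x)>0$, $\mu$ is flat and $n\mu([x,x+\frac1n])\to w(x)$. This gives (b). If such an $x$ lies in $\Sigma_0$, neither $nh_n(x)$ nor $K_n(x,x)/n$ can tend to $0$ or $\infty$ along a subsequence, since $\nu_n$ converges along a further subsequence. This proves (a) for $v_k=p_k(x)$.

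The polynomials $a_1q_{k+1}$ are orthonormal for the measure with parameters $\{a_{k+1},b_{k+1}\}$. Its $m$-function $m_1$ obeys $-1/m=z-b_1+a_1^2m_1$, so its weight is positive a.e.\ on $\{w>0\}$. Hence the bound holds for $q_k(x)$ also, and so for every solution.
\end{proof}

\section{Jacobi Parameters, Examples, and Counterexamples}\label{s6}

\noindent(a) \emph{A criterion in terms of solutions.} Theorem~\ref{TA} can be restated without reference to the measure.

\begin{theorem}\label{Tsol}
Suppose the density of states exists on $I$. There is uniform clock behavior in $I$ if and only if
\begin{equation}\label{slow}
\max_{n\le N\le2n}\Biggl|\frac{N^{-1}\sum_{k<N}v_k^2}{n^{-1}\sum_{k<n}v_k^2}-1\Biggr|\to0
\end{equation}
uniformly over $x$ in compact subsets of $I$ and over nonzero real solutions $v$ of \eqref{rec} for $k\ge1$.
\end{theorem}

\begin{proof}
Let $n\to\infty$ with $x$ varying in a compact subset of $I$. Assume \eqref{slow}. In the construction of Section~\ref{s2}, choose $h,\alpha,\beta$ so that $\sum_{k<n}e_ke_k^T=\pi\one$. Iterating \eqref{slow} and polarizing gives $\sum_{k<sn}e_ke_k^T\to\pi s\one$ for each $s>0$. So $H\to\frac12\one$, and Lemma~\ref{Lcan} gives quasi-clock behavior on compact subsets. Now use Theorems~\ref{TB} and \ref{TA}.

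Conversely, choose $h,\alpha,\beta$ as in Theorem~\ref{Tsuff}. By \eqref{sine0}, \eqref{chr}, and flatness, the upper left entry of $\sum_{k<N}e_ke_k^T=\int_0^{t_N}H$ is $\pi N/n+o(1)$. Since $H\to\frac12\one$, the whole matrix is $(\pi N/n)\one+o(1)$. This is \eqref{slow}.
\end{proof}

\noindent(b) \emph{Beyond bounded variation.} The next result allows, in particular, any $o(1/n)$ perturbation of the parameters in Theorem~\ref{TLS}.

\begin{corollary}\label{Cdy}
If $a_n\to1$, $b_n\to0$, and
\begin{equation}\label{dy}
\sum_{k=n}^{2n}(|a_{k+1}-a_k|+|b_{k+1}-b_k|)\to0,
\end{equation}
there is uniform clock behavior in $(-2,2)$.
\end{corollary}

\begin{proof}
Let $x$ range over a compact subset of $(-2,2)$. For a nonzero real solution $v$, put $W_k=a_k(v_k^2+v_{k-1}^2)-(x-b_{k+1})v_kv_{k-1}$. For large $k$ this is comparable to $v_k^2+v_{k-1}^2$. It is conserved when the parameters are constant, so
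\[
|W_{k+1}-W_k|\le C(|a_{k+1}-a_k|+|b_{k+2}-b_{k+1}|)W_k.
\]
Thus $W_N/W_n\to1$ uniformly for $n\le N\le2n$. By iteration, $v_k^2\le C(n/(k+1))^{1/2}W_n$ for $k\le n$ and $n$ large. So the terms with $k<\eps n$ contribute $O(\sqrt\eps)\,nW_n$ to $\sum_{k<n}v_k^2$.

Divide the remaining range into blocks of a fixed length $L$. On each block, $v$ is within $o(W_n^{1/2})$ of a solution of the free recursion. Hence the mean of $v_k^2$ over the block is $(1+O(1/L)+o(1))\,2W_n/(4-x^2)$. It follows that $\frac1n\sum_{k<n}v_k^2\sim2W_n/(4-x^2)$ uniformly, which gives \eqref{slow}.
\end{proof}

\begin{example}
The limit in \eqref{dy} cannot be replaced by a small positive constant. For $\alpha>0$, the weight $c|x|^\alpha(4-x^2)^{1/2}$ has $b_n=0$ and $a_n=1-(-1)^n\alpha/(2n)+O(n^{-2})$, by the formulas for Jacobi polynomials. The sum in \eqref{dy} tends to $\alpha\log2$. The measure is not flat at $0$, so by Theorem~\ref{TB} even quasi-clock behavior fails there.
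\end{example}

\noindent(c) \emph{The exceptional set.} In Theorem~\ref{TC} one cannot take $\Sigma_0=\Sigma$.

\begin{example}\label{Eleb}
We construct a weight $w>0$ on $[-2,2]$ that has a Lebesgue point at $0$, but for which $\liminf nh_n(0)=0$.

Divide the positive integers into consecutive blocks $B_j$ with $\#B_j=j^3$. For $k\in B_j$, let $O_k$ be the open interval with center $2^{-k}$ and radius $r_k=2^{-k}/(4j)$. Let $F_j=[-2,2]\setminus\bigcup_{k\in B_j}O_k$. The Green's function $\gamma_j$ of $F_j$ dominates that of $\{x:r_k\le|x-2^{-k}|\le4\}$, so $\gamma_j\ge cr_k$ on the middle half of $O_k$. As in \eqref{rho}, the equilibrium density of $F_j$ at $0$ is
\[
\pi^{-2}\int\gamma_j(t)\,t^{-2}\,dt\ge c'\sum_{k\in B_j}4^kr_k^2=c''j.
\]
By \eqref{chr} for the regular measure $\chi_{F_j}dx$, there is $n_j\ge j$ with $K_{n_j}(0,0;\chi_{F_j}dx)>\frac12c''jn_j$. This inequality persists for the weight $w_j$ equal to $1$ on $F_j$ and to a sufficiently small $\delta_j\in(0,1)$ on $[-2,2]\setminus F_j$.

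Let $w=\min_jw_j$. Then $w>0$ on $[-2,2]$, so the measure is regular \cite{ST} and has the arcsine density of states. The origin is a Lebesgue point, with $w(0)=1$. Since $K_n(0,0)$ increases when the measure decreases, $K_{n_j}(0,0;w\,dx)/n_j\to\infty$. After normalizing the measure, \eqref{sine} gives $n_jh_{n_j}(0)\to0$.
\end{example}

\appendix
\section{Standard Tools}

\noindent\textbf{(a) The recursion} \cite{Fr,SiCD}. Let $J_n$ be the $n\times n$ Jacobi matrix with diagonal $b_1,\dots,b_n$ and off-diagonal $a_1,\dots,a_{n-1}$. Its eigenvalues are the zeros $\xi$ of $p_n$, with eigenvectors $(p_k(\xi))_{k<n}$. The $(n,n)$ entry of $(J_n-z)^{-1}$ is $g_n=-p_{n-1}/(a_np_n)$. It is the $m$-function of a probability measure on these zeros. The CD formula
\[
(z-\bar z')K_n(z,z')=a_n\bigl(p_n(z)\overline{p_{n-1}(z')}-p_{n-1}(z)\overline{p_n(z')}\bigr)
\]
gives
\begin{equation}\label{diag}
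\begin{gathered}
\Ima z\,K_n(z,z)=|a_np_n(z)|^2\Ima g_n(z),\\
K_n(\xi,\xi)=a_np_n'(\xi)p_{n-1}(\xi).
\end{gathered}
\end{equation}
The second kind polynomials solve \eqref{rec} for $k\ge1$, with $q_0=0$ and $q_1=1/a_1$. They obey
\begin{equation}\label{wr}
a_k(q_kp_{k-1}-q_{k-1}p_k)=1,\qquad(q_k+mp_k)(z)=\int\frac{p_k(t)\,d\mu(t)}{t-z}.
\end{equation}

\smallskip\noindent\textbf{(b) Zeros} \cite{Fr,SiCD}. The zeros of $p_n$ and $p_{n+1}$ interlace. If $n>k$, there is a zero of $p_n$ between any two zeros of $p_k$. The Markov--Stieltjes inequalities give, for $j<k$,
\begin{equation}\label{MS}
\sum_{j<l<k}\lambda_{n,l}\le\mu([x_{n,j},x_{n,k}])\le\sum_{j\le l\le k}\lambda_{n,l}.
\end{equation}

\smallskip\noindent\textbf{(c) Canonical systems} \cite[Ch.~5]{Re}, \cite{ELS}. Let $H(t)$, $t\ge0$, be a measurable family of real nonnegative $2\times2$ matrices of trace $1$. Define $Y$ by
\begin{equation}\label{can}
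\partial_tY=\zeta\cJ HY,\qquad Y(0,\zeta)=\one,\qquad\cJ=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}
For $\zeta\in\C_+$, the Weyl function $m_H(\zeta)$ is determined by the condition $Y(\cdot,\zeta)(m_H(\zeta),1)^T\in L^2(H\,dt)$. By de Branges's uniqueness theorem and compactness, the following are equivalent for a sequence of such systems:
\begin{enumerate}
\item[(i)] $m_H\to i$ locally uniformly in $\C_+$;
\item[(ii)] $\int_0^tH\to\frac t2\one$ for every $t$;
\item[(iii)] $Y(t,\zeta)\to\exp(t\zeta\cJ/2)$ locally uniformly in $(t,\zeta)$.
\end{enumerate}
We then write $H\to\frac12\one$.

\smallskip\noindent\textbf{(d) Two classical theorems.} The Laguerre--P\'olya theorem \cite[Ch.~VIII]{Lev}: if polynomials with only real zeros converge uniformly near $0$ to a function that is not identically zero, they converge locally uniformly on $\C$. Loomis's theorem \cite{Loo}: if the Poisson integral of a positive measure has a finite vertical limit at $x$, the symmetric derivative of the measure exists at $x$ and equals that limit.

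\end{document}
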